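\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\title[K-unstable Fano manifolds without vector fields]{On K-unstable Fano manifolds of Picard number one without holomorphic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano manifold, K-stability, K\"ahler-Ricci soliton, isotropic Grassmannian}
\subjclass[2020]{32Q20, 14J45, 53E30}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{rema}[defi]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
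\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\begin{abstract}
Odaka-Okada conjectured that Fano manifolds of Picard number one are K-semistable. Counterexamples were found by Fujita and others, all of them with automorphism groups of positive dimension. In this paper, we show that the conjecture also fails for manifolds without holomorphic vector fields. Our examples have stable tangent bundles and arbitrarily small stability thresholds. Every Fano manifold in their deformation classes is K-unstable, admits no K\"ahler-Ricci soliton, and develops a type II singularity along the K\"ahler-Ricci flow. We also construct a K-unstable Fano fivefold of Picard number one and index two.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a complex Fano manifold of dimension $n$ and Picard number one. We write
\[
\Pic(X)=\Z L,\qquad -K_X=rL,
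\]
where $L$ is ample and the integer $r$ is the index of $X$. By the work of Chen-Donaldson-Sun \cite{CDS15} and Tian \cite{Tian15}, the existence of a K\"ahler-Einstein metric on $X$ is decided by K-polystability. The weaker condition of K-semistability is equivalent to the inequality $\delta(X)\geq 1$ for the stability threshold (cf. Definition \ref{defi:delta}), and $X$ is called K-unstable if it fails.

There are two classical kinds of obstruction to K\"ahler-Einstein metrics. Those of Matsushima and Futaki come from holomorphic vector fields, and that of Kobayashi and L\"ubke from the slope instability of the tangent bundle $T_X$. Tian \cite{Tian97} found that some special deformations of the Mukai-Umemura threefold escape both kinds and still have no K\"ahler-Einstein metric. These threefolds are nevertheless K-semistable, and Odaka-Okada \cite[Conjecture 5.1]{OO13} conjectured that so is every Fano manifold of Picard number one.

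Fujita \cite{Fuj17} disproved the conjecture with the quintic del Pezzo fourfold and fivefold. Further counterexamples are Pasquier's non-homogeneous horospherical manifolds \cite{Pas09}, whose greatest Ricci lower bounds were computed by Hwang-Kim-Park \cite{HKP21}, and an example of Kanemitsu \cite{Kan22}. All of these have automorphism groups of positive dimension and index at least three. To our knowledge, the conjecture has remained open for manifolds with finite automorphism group, even in the following weak form: if $H^0(X,T_X)=0$ and $T_X$ is stable, is some deformation of $X$ K-semistable?

We answer this question in the negative. Let $Y_k$ be the odd symplectic Grassmannian of $k$-dimensional subspaces of $\C^{2k+1}$ which are isotropic for a skew form of rank $2k$. Our main result is:
\begin{theo}\label{theo:main}
Let $r\geq 11$, and let $X\subset Y_{2r-1}$ be any smooth hypersurface of degree $r+1$ with respect to the Pl\"ucker embedding. Then $X$ is a Fano manifold of dimension $2r^2+r-2$, Picard number one and index $r$, and the following hold.\\
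(1) $H^0(X,T_X)=0$, and $T_X$ is stable.\\
(2) Every Fano manifold $X'$ which is deformation equivalent to $X$ is K-unstable. More precisely,
\begin{equation}\label{eq:main}
\delta(X')<\sqrt{\frac{32}{\pi r}}<1 .
\end{equation}
The same bound holds for every $\Q$-Fano variety admitting a $\Q$-Gorenstein smoothing to such manifolds.\\
(3) No Fano manifold deformation equivalent to $X$ admits a non-trivial $\C^*$-action.
\end{theo}
Here deformation equivalence is taken through smooth families of Fano manifolds. By (2), these families contribute no point, smooth or singular, to the K-moduli space. Combining (2) and (3), we also obtain:
\begin{coro}\label{coro:flow}
Let $X'$ be a Fano manifold deformation equivalent to $X$. Then $c_1(X')$ contains neither a K\"ahler-Ricci soliton nor an extremal metric. For any initial metric in $c_1(X')$, the limit of the normalized K\"ahler-Ricci flow is a singular variety, and the flow is of type II, i.e., its curvature is unbounded.
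\end{coro}
Fano manifolds with type II flows were first found by Li-Tian-Zhu \cite{LTZ18} among group compactifications, and Miao-Tian \cite{MT22} showed that all the threefolds in the Mori-Mukai family 2.23 have this property. Those examples have Picard number at least two.

The method used for Theorem \ref{theo:main} also applies to special hypersurfaces, and this allows us to lower the index:
\begin{theo}\label{theo:two}
There exists a Fano manifold $X$ of dimension five, Picard number one and index two such that
\[
\delta(X)\leq\frac{1647}{1655}<1 .
\]
\end{theo}
Together with \cite{Fuj17} and \cite{HKP21}, this shows that the Odaka-Okada conjecture fails in every index $r\geq2$. We do not settle the case of index one, and we make no claim about the automorphism group of the fivefold in Theorem \ref{theo:two}.

In both theorems, $X$ is a hypersurface in a manifold $Y$ with a $\C^*$-action. The action does not preserve $X$, but degenerates it to an invariant hypersurface, whose singularities we do not control. The weights of the limit can still be computed on $Y$, from the degree and the weight of its equation. Computations of this kind were carried out for Futaki invariants of complete intersections by Lu \cite{Lu99} and Arezzo-Della Vedova \cite{AV11}, and for modified Futaki invariants by Takahashi \cite{Tak16}. We use the equivariant Koszul complex as in \cite[\S 5]{AV11} and \cite[\S 4]{Tak16}. That $\delta(Y_k)$ tends to zero is due to \cite{HKP21}. Theorem \ref{theo:main} comes from comparing two ranges: a hypersurface of index $r$ in $Y_k$ is K-unstable once $r\geq4\sqrt{(k+1)/\pi}$, and it has no vector fields once $r<(k+2)/2$. For large $k$ these ranges overlap.

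In \S 2, we collect the known results that we need. In \S 3, we estimate the stability threshold of hypersurfaces. In \S 4, we study their vector fields and deformations, and prove Theorem \ref{theo:main} and Corollary \ref{coro:flow}. The example of Theorem \ref{theo:two} is constructed in \S 5.

\section{Preliminaries}
\subsection{Stability threshold}
Let $X$ be a $\Q$-Fano variety and $L$ an ample line bundle with $-K_X\sim_{\Q}rL$. For a divisorial valuation $v$ on $X$, we denote its log discrepancy by $A_X(v)$ and put
\[
S_L(v)=\lim_{m\to\infty}\frac{1}{m\,h^0(X,mL)}\max_{\{s_i\}}\sum_i v(s_i),
\]
where $\{s_i\}$ runs over the bases of $H^0(X,mL)$. The limit exists by \cite{BJ20}.
\begin{defi}[\cite{FO18}, \cite{BJ20}]\label{defi:delta}
The stability threshold of $X$ is
\[
\delta(X)=\inf_v\frac{A_X(v)}{r\,S_L(v)} .
\]
\end{defi}
The variety $X$ is K-semistable if and only if $\delta(X)\geq1$ \cite{FO18,BJ20}. In particular, it has no K\"ahler-Einstein metric if $\delta(X)<1$. We will also use:
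\begin{theo}[\cite{BLX22}]\label{theo:blx}
In a $\Q$-Gorenstein family of $\Q$-Fano varieties over a normal base, the function $\min\{1,\delta\}$ of the fiber is constructible and lower semicontinuous.
\end{theo}

\subsection{Torus actions}
Let $Y$ be a projective manifold of dimension $N$ with a $\C^*$-action, and $L$ a linearized ample line bundle. Put $R_m=H^0(Y,mL)$ and let $w(m)$ be the sum of the weights on $R_m$. For large $m$, both $\dim R_m$ and $w(m)$ are polynomials in $m$, and we write
\begin{equation}\label{eq:ab}
\begin{gathered}
\dim R_m=\frac{a_0}{N!}m^N+O(m^{N-1}),\\
w(m)=\frac{b_0}{(N+1)!}m^{N+1}+O(m^N).
\end{gathered}
\end{equation}
We set $\Sigma(Y)=b_0/a_0$. Thus the average weight on $R_m$, divided by $m$, tends to $\Sigma(Y)/(N+1)$.

For a connected component $F$ of the fixed locus, let $a_F$ and $b_F$ be the numbers of positive and negative weights on its normal bundle. By \cite{BB73}, the sets
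\[
Y^+(F)=\{y:\lim_{t\to0}t\cdot y\in F\},\qquad Y^-(F)=\{y:\lim_{t\to\infty}t\cdot y\in F\}
\]
are affine bundles over $F$ of codimension $b_F$ and $a_F$ in $Y$ respectively. Moreover, by \cite{CS79}, the Hodge numbers satisfy
\begin{equation}\label{eq:bb}
h^{p,q}(Y)=\sum_F h^{p-a_F,q-a_F}(F)=\sum_F h^{p-b_F,q-b_F}(F).
\end{equation}

\subsection{Odd symplectic Grassmannians}\label{sec:odd}
Let $k\geq2$ and $V=V_0\oplus\C e$, where $V_0$ is a symplectic vector space of dimension $2k$. We extend its form to a skew form on $V$ with kernel $\C e$. Let $Y=Y_k\subset\Gr(k,V)$ be the variety of isotropic subspaces and $L=\cO(1)$ the Pl\"ucker line bundle.
\begin{theo}\label{theo:known}
(1) (\cite{Mih07}, \cite{Pas09}) $Y$ is smooth of dimension $N=k(k+3)/2$, with $\Pic(Y)=\Z L$ and $-K_Y=(k+2)L$.\\
(2) (\cite{PP10}) $H^1(Y,T_Y)=0$.\\
(3) (\cite{Kan21}) $T_Y$ is stable.
\end{theo}
In Pasquier's classification, which is used in the last two references, $Y$ is the variety of type $(C_k,\omega_k,\omega_{k-1})$.

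Let $\C^*$ act by scaling $e$. The fixed locus in $Y$ consists of the Lagrangian Grassmannian $\LG$ of $V_0$ and
\[
Z=\{U\in Y: e\in U\}.
\]
The latter is the variety of isotropic $(k-1)$-dimensional subspaces of $V_0$, so it has dimension $(k-1)(k+4)/2=N-2$. Both components are rational homogeneous. Hence \eqref{eq:bb} gives
\begin{equation}\label{eq:hodgeY}
h^{p,q}(Y)=0\quad(p\neq q),\qquad b_4(Y)=b_4(\LG)+1\geq2 .
\end{equation}
We linearize $L$ so that the Pl\"ucker coordinates involving the coordinate dual to $e$ have weight $0$, and the others have weight $1$. Those of weight $1$ vanish on $Z$.

\section{The estimate of the stability threshold}
We begin with a formula which is valid for any ambient manifold.
\begin{prop}\label{prop:hyp}
Let $(Y,L)$ be a polarized manifold of dimension $N\geq2$ with a linearized $\C^*$-action, and $X=\{f=0\}$ a smooth Fano hypersurface, where $f\in R_d$. Let $\alpha$ be the lowest weight which occurs in $f$. Suppose that $v$ is a divisorial valuation on $X$ such that, for all large $m$,
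\begin{equation}\label{eq:dominate}
v(s|_X)\geq j\quad\text{for every $s\in R_m$ of weight $j$.}
\end{equation}
Then we have
\[
S_L(v)\geq\frac1N\left(\Sigma(Y)-\frac{\alpha}{d}\right).
\]
\end{prop}
\begin{proof}
Let $f_0$ be the component of $f$ of weight $\alpha$. The ring $\bigoplus R_m$ is a domain, so the Koszul sequence
\[
0\longrightarrow R_{m-d}\xrightarrow{\ f_0\ }R_m\longrightarrow R_m/f_0R_{m-d}\longrightarrow0
\]
is exact. Choose weight vectors $s_i\in R_m$ which map to a basis of the quotient. They are also linearly independent modulo $fR_{m-d}$. Indeed, if $\sum c_is_i=fg$ with $g\neq0$, then the components of lowest weight give a non-trivial relation among the $s_i$ modulo $f_0$. For large $m$ we have $H^0(X,mL)=R_m/fR_{m-d}$, so the $s_i|_X$ form a basis of this space. By \eqref{eq:ab}, their number is
\[
\frac{d\,a_0}{(N-1)!}m^{N-1}+O(m^{N-2}).
\]
By \eqref{eq:dominate} and the exact sequence,
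\begin{align*}
\sum_iv(s_i|_X)&\geq w(m)-w(m-d)-\alpha\dim R_{m-d}\\
&=\frac{d\,b_0-\alpha a_0}{N!}m^N+O(m^{N-1}).
\end{align*}
Dividing and letting $m\to\infty$, we obtain the assertion.
\end{proof}
In the rest of this section, $Y=Y_k$ carries the action of \S\ref{sec:odd}. We put
\[
I_k=\int_0^1(1-t^2)^k\,dt .
\]
The next lemma is a form of the barycenter computation in \cite{HKP21}. We include a short proof.
\begin{lemm}\label{lemm:sigma}
We have $\Sigma(Y)=(N+1)I_k$ and $I_k>\frac12\sqrt{\pi/(k+1)}$.
\end{lemm}
\begin{proof}
A point of $Y\setminus Z$ is the graph of a linear form on a Lagrangian subspace of $V_0$. Thus $Y\setminus Z$ is the total space of $\cU^*$, where $\cU$ is the tautological bundle on $\LG$, and $L$ is the pull-back of $\det\cU^*$. Since $Z$ has codimension two, the Borel-Weil theorem gives
\[
R_m=\bigoplus_{i\geq0}H^0\bigl(\LG,\Sym^i\cU\otimes(\det\cU^*)^m\bigr)=\bigoplus_{j=0}^mW_{(m,\ldots,m,j)} .
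\]
Here $j=m-i$ is the $\C^*$-weight, and $W_\lambda$ is the irreducible representation of ${\rm Sp}(V_0)$ with highest weight $\lambda$.

The positive roots are $\epsilon_a\pm\epsilon_b$ ($a<b$) and $2\epsilon_a$. Those involving $\epsilon_k$ take the values $m-j$ and $m+j$, each $k-1$ times, and $2j$ on $(m,\ldots,m,j)$. Among the others, $k(k-1)/2$ take the value $2m$ and the rest vanish. So the Weyl dimension formula yields
\[
\dim W_{(m,\ldots,m,j)}=C\,m^{N-1}\,t(1-t^2)^{k-1}+O(m^{N-2}),\qquad t=j/m,
\]
uniformly in $j$, with a constant $C>0$. Integrating by parts, we get
\[
\frac{\Sigma(Y)}{N+1}=\frac{\int_0^1t^2(1-t^2)^{k-1}dt}{\int_0^1t(1-t^2)^{k-1}dt}=I_k .
\]
Finally, the Wallis integrals $J_l=\int_0^{\pi/2}\cos^l\theta\,d\theta$ decrease strictly and satisfy $J_lJ_{l+1}=\pi/(2l+2)$. Since $I_k=J_{2k+1}$, we have $I_k^2>\pi/(4k+4)$.
\end{proof}
\begin{prop}\label{prop:delta}
Let $X\subset Y_k$ be a smooth hypersurface of degree $d$ with $r:=k+2-d\geq1$. Then $X$ is a Fano manifold with $\Pic(X)=\Z L$ and index $r$, and
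\[
\delta(X)\leq\frac{2N}{r(N+1)I_k}<\frac4r\sqrt{\frac{k+1}{\pi}} .
\]
\end{prop}
\begin{proof}
The first assertion follows from the Lefschetz theorem and the adjunction formula. Since $X$ is ample, it meets $Z$. Let $Z'$ be an irreducible component of $X\cap Z$. Its codimension in $X$ is one or two, so the order of vanishing $v$ at its generic point is a divisorial valuation with $A_X(v)\leq2$.

For large $m$, an element of $R_m$ of weight $j$ is a linear combination of monomials in the Pl\"ucker coordinates, each with $j$ factors of weight $1$. These factors vanish on $Z'$, so \eqref{eq:dominate} holds. If the equation $f$ of $X$ had no component of weight $0$, then it would vanish on $Z$, because $Z$ is fixed and $L|_Z$ has weight $0$. In that case $Z$ would be a divisor in $X$, hence ample. This is impossible, since $Z$ is disjoint from $X\cap\LG$, which has positive dimension. Thus $\alpha=0$.

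Now Proposition \ref{prop:hyp} and Lemma \ref{lemm:sigma} give $S_L(v)\geq(N+1)I_k/N$, and both inequalities follow.
\end{proof}

\section{Vector fields and deformations}
Throughout this section, $X\subset Y=Y_k$ is a smooth hypersurface of degree $d$ and dimension $n=N-1\geq4$, and we assume that
\begin{equation}\label{eq:range}
1\leq r=k+2-d<d .
\end{equation}
We will use the Akizuki-Nakano theorem: on a polarized manifold $M$, the group $H^q(M,\Omega_M^p(t))$ vanishes if $t<0$ and $p+q<\dim M$, or if $t>0$ and $p+q>\dim M$. The lifting of twisted forms in the next proof is a standard device (cf. \cite{PW95}).
\begin{lemm}\label{lemm:stable}
We have $H^0(X,T_X)=0$, and $T_X$ is stable.
\end{lemm}
\begin{proof}
Let $1\leq p\leq n-1$ and $t\leq r$. Consider the exact sequences
\begin{gather*}
0\to\Omega_Y^p(t-d)\to\Omega_Y^p(t)\to\Omega_Y^p(t)|_X\to0,\\
0\to\Omega_X^{p-1}(t-d)\to\Omega_Y^p(t)|_X\to\Omega_X^p(t)\to0 .
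\end{gather*}
Since $t<d$, the left terms have no first cohomology. Hence every section of $\Omega_X^p(t)$ lifts to a section of $\Omega_Y^p(t)$. By Theorem \ref{theo:known} (3), the bundle $\Omega_Y^p$ is semistable of slope $-p(k+2)/N$, in units of $L$. As $k+2>2r$, we conclude that
\begin{equation}\label{eq:forms}
H^0(X,\Omega_X^p(t))\neq0\ \Longrightarrow\ t>\frac{2pr}{n+1}.
\end{equation}
For $p=n-1$ and $t=r$, the last inequality is false. Therefore $T_X\simeq\Omega_X^{n-1}(r)$ has no non-zero section.

If $T_X$ is not stable, then $\Omega_X$ has a subsheaf of some rank $1\leq p\leq n-1$ and determinant $\cO(-t)$ with $t\leq pr/n$. This gives a non-zero section of $\Omega_X^p(t)$, contrary to \eqref{eq:forms}.
\end{proof}
Fano manifolds have unobstructed deformations, since $H^2(T)=0$ by the Akizuki-Nakano theorem. So their moduli stack is smooth, and its connected components are irreducible. Let $\cM$ be the component containing $X$. Its points are the Fano manifolds deformation equivalent to $X$.
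\begin{lemm}\label{lemm:complete}
The smooth hypersurfaces of degree $d$ in $Y$ form a dense open subset of $\cM$.
\end{lemm}
\begin{proof}
We have $H^1(Y,T_Y)=0$ by Theorem \ref{theo:known} (2), and
\[
H^2(Y,T_Y(-d))=H^2(Y,\Omega_Y^{N-1}(r))=0 .
\]
Hence $H^1(X,T_Y|_X)=0$, and the normal bundle sequence shows that $H^0(X,\cO(d))\to H^1(X,T_X)$ is surjective. Moreover $H^0(Y,\cO(d))\to H^0(X,\cO(d))$ is surjective, as $H^1(Y,\cO_Y)=0$. So the family of smooth members of $|dL|$ has surjective Kodaira-Spencer map at every point. Its classifying map to $\cM$ is therefore smooth, and has open image.
\end{proof}
The special members of $\cM$ need not be hypersurfaces in $Y$. We exclude $\C^*$-actions on them by means of Hodge numbers.
\begin{lemm}\label{lemm:hodge}
Assume $n\geq5$. Every $X'\in\cM$ satisfies $b_2(X')=1$, $b_4(X')\geq2$ and $h^{n-1,1}(X')\neq0$.
\end{lemm}
\begin{proof}
These numbers are constant on $\cM$, so we may take $X'=X$. The first two assertions follow from the Lefschetz theorem, Theorem \ref{theo:known} (1) and \eqref{eq:hodgeY}. In the exact sequence
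\[
H^n(Y,\Omega_Y)\to H^n(X,\Omega_Y|_X)\to H^{n+1}(Y,\Omega_Y(-d)),
\]
the first term vanishes by \eqref{eq:hodgeY}. The last term is dual to $H^0(Y,T_Y(-r))$, which vanishes because $T_Y$ is stable of slope $(k+2)/N<1$. Thus $H^n(X,\Omega_Y|_X)=0$, and the conormal sequence gives a surjection
\[
H^{n-1}(X,\Omega_X)\longrightarrow H^n(X,\cO(-d))\simeq H^0(X,\cO(d-r))^*\neq0 .\qedhere
\]
\end{proof}
\begin{lemm}\label{lemm:noaction}
Let $M$ be a Fano manifold of dimension $n\geq5$ with $b_2(M)=1$ and $h^{n-1,1}(M)\neq0$. If $M$ has a non-trivial $\C^*$-action, then $b_4(M)=1$.
\end{lemm}
\begin{proof}
Note that every non-zero effective divisor on $M$ is ample. By \eqref{eq:bb}, there is a fixed component $F$ with $h^{n-1-a_F,1-a_F}(F)\neq0$. Since $\dim F=n-a_F-b_F$, we have $a_F\leq1$ and $b_F\leq1$.

Suppose that $F$ is a divisor. Then the other fixed components are points, being disjoint from $F$. As $\{a_F,b_F\}=\{0,1\}$, the two formulas in \eqref{eq:bb} give
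\[
h^{n-1,1}(M)=h^{n-2,0}(F)=h^{n-2,0}(M)=0,
\]
a contradiction. Hence $a_F=b_F=1$.

We now apply \eqref{eq:bb} to $h^{1,1}(M)=1$. The component $F$ contributes $1$ to both sums. Therefore the component with $b=0$ and the component with $a=0$ are points, say $p^+$ and $p^-$, and $F$ is the only component with $a=1$ or $b=1$. Let $D^\pm$ be the closure of $M^\pm(F)$, which is a prime divisor. The open cell $M^\pm(p^\pm)\simeq\C^n$ is affine, so its complement has pure codimension one, and must be $D^\pm$. In particular, every fixed point other than $p^+$ and $p^-$ lies in
\[
B=D^+\cap D^- .
\]

We claim that $B=F$. Take a moment map $\mu$ for the circle action, with the sign for which $\mu(t\cdot x)$ is strictly increasing in $t>0$ unless $x$ is fixed. Then $\mu\geq\mu(F)$ on $D^+$ and $\mu\leq\mu(F)$ on $D^-$. So $\mu$ is constant on the invariant set $B$, and $B$ consists of fixed points. On the other hand, $M\setminus B$ is a union of two affine open sets with affine intersection. By the Andreotti-Frankel theorem and the Mayer-Vietoris sequence, its homology vanishes in degrees greater than $n+1$. By duality, $H^i(M,B;\Q)=0$ for $i\leq n-2$. Since $n\geq5$, it follows that $B$ is connected and $b_2(B)=1$. As $B$ contains $F$, this proves the claim.

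Thus the fixed locus is $\{p^+\}\sqcup F\sqcup\{p^-\}$, and \eqref{eq:bb} gives $b_4(M)=b_2(F)=1$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{theo:main}]
We take $k=2r-1$ and $d=r+1$. Then \eqref{eq:range} holds and $n=2r^2+r-2$. The assertion (1) is Lemma \ref{lemm:stable}, and (3) follows from Lemmas \ref{lemm:hodge} and \ref{lemm:noaction}.

Proposition \ref{prop:delta} gives $\delta(X)<\sqrt{32/(\pi r)}$ for every smooth hypersurface $X$ of degree $d$, and $32/\pi<11$. These hypersurfaces are open and dense in $\cM$ by Lemma \ref{lemm:complete}. Applying Theorem \ref{theo:blx} to a smooth atlas of $\cM$, we obtain \eqref{eq:main} for every $X'\in\cM$. Applying it to a smoothing, we obtain the last assertion of (2).
\end{proof}
\begin{proof}[Proof of Corollary \ref{coro:flow}]
A K\"ahler-Ricci soliton or an extremal metric in $c_1(X')$ is either K\"ahler-Einstein, or has a non-zero real holomorphic Killing field. The first case is excluded by Theorem \ref{theo:main} (2). In the second case, the linear algebraic group ${\rm Aut}(X')$ contains a compact torus of positive dimension, hence a copy of $\C^*$. This is excluded by Theorem \ref{theo:main} (3).

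By \cite{CSW18}, the Gromov-Hausdorff limit $X_\infty$ of the normalized flow is a $\Q$-Fano variety obtained from $X'$ by two successive flat degenerations. It carries a K\"ahler-Ricci soliton which is smooth on the regular locus. If $X_\infty$ were smooth, it would belong to $\cM$, contrary to the first paragraph. Finally, if the curvature were bounded, then Perelman's diameter and non-collapsing estimates \cite{ST08} and Hamilton's compactness theorem would make the limit smooth.
\end{proof}

\section{An example of index two}
In this section, we apply Proposition \ref{prop:hyp} with $\alpha>0$. Let $V=\C^7$ have coordinates
\[
x_0,\ x_1,\ x_2,\ x_3,\ y_3,\ y_4,\ y_5,
\]
and let $\C^*$ act so that the weight of each coordinate is its subscript. The skew forms
\begin{align*}
\sigma_5&=x_0\wedge y_5+x_1\wedge y_4+x_2\wedge y_3,\\
\sigma_6&=x_1\wedge y_5+x_2\wedge y_4+x_3\wedge y_3
\end{align*}
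have weights $5$ and $6$. Let $\cU$ be the tautological bundle on $G=\Gr(3,V)$, and $Y\subset G$ the zero locus of the section $(\sigma_5,\sigma_6)$ of $(\wedge^2\cU^*)^{\oplus2}$. The pair $(\sigma_5,\sigma_6)$ is the Kronecker normal form of a general pair of skew forms in dimension seven (cf. \cite{Tho91}). Since $\wedge^2\cU^*$ is globally generated, the section is therefore transverse to the zero section. So $Y$ is smooth of dimension $6$, and $-K_Y=3L$ for the Pl\"ucker line bundle $L$. This sixfold is studied in \cite{Kuz26}, and its linear sections of codimension two appear in K\"uchle's list \cite{Kuc95}. The same construction in $\Gr(2,5)$ gives Fujita's quintic del Pezzo fourfold.
\begin{lemm}\label{lemm:pic}
$Y$ is connected and $\Pic(Y)=\Z L$.
\end{lemm}
\begin{proof}
Write $V=E\oplus E'$, where $E=\{y=0\}$ and $E'=\{x=0\}$. In this proof only, we use the action which scales $E'$; it also preserves $Y$. At a fixed point $U=U_1\oplus U_2$, with $U_1\subset E$, $U_2\subset E'$ and $\dim U_2=j$, the number of negative weights on $T_UY$ is
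\[
\dim{\rm Hom}(U_2,E/U_1)-2\dim\wedge^2U_2=j(j+1)-j(j-1)=2j .
\]
The fixed locus with $j=0$ is $\Gr(3,E)\simeq\PP^3$. Hence, outside a closed subset of codimension at least two, $Y$ is an affine bundle over this $\PP^3$, on which $L$ restricts to $\cO(1)$.
\end{proof}
The lowest weight of a Pl\"ucker coordinate is $3$, and it is attained only by $x_0\wedge x_1\wedge x_2$. From now on, we twist the linearization of $L$ by subtracting $3$ from the weights of the Pl\"ucker coordinates.
\begin{lemm}\label{lemm:sigma2}
With this linearization, we have $\Sigma(Y)=1838/61$.
\end{lemm}
\begin{proof}
First consider any $\C^*$-action with weights $w_1,\ldots,w_7$ on $V^*$, for which the two forms have weights $\alpha_1,\alpha_2$, and give $L=\det\cU^*$ the natural linearization. Let $t_1,t_2,t_3$ be the equivariant Chern roots of $\cU^*$. As in \cite[\S 5]{AV11} and \cite[\S 4]{Tak16}, the Koszul resolution of $\cO_Y$ and the equivariant Riemann-Roch formula express $a_0$ and $b_0$ as the equivariant integrals
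\begin{equation}\label{eq:euler}
\int_G(t_1+t_2+t_3)^l\prod_{c=1}^2\prod_{i<j}(t_i+t_j-\alpha_c)
\end{equation}
for $l=6$ and $l=7$ respectively.

By the Gysin formula for $G$, the integral of a Schur polynomial $s_\lambda(t)$ is $s_{\lambda-(4,4,4)}(w)$ if $\lambda_3\geq4$, and is zero otherwise. We have $\prod_{i<j}(t_i+t_j)=s_{(2,1,0)}(t)$. The following table lists the terms of $s_{(2,1,0)}^2=\sum c_\nu s_\nu$ in three variables, together with the numbers $f^{\lambda/\nu}$ of standard tableaux of skew shape $\lambda/\nu$.
\[
\begin{array}{c|ccccc}
\nu&(4,2,0)&(4,1,1)&(3,3,0)&(3,2,1)&(2,2,2)\\ \hline
c_\nu&1&1&1&2&1\\
f^{(4,4,4)/\nu}&9&5&10&16&5\\
f^{(5,4,4)/\nu}&63&35&50&77&21
\end{array}
\]
The last two rows are given by Aitken's formula
\[
f^{\lambda/\nu}=|\lambda/\nu|!\,\det\left(\frac{1}{(\lambda_i-\nu_j-i+j)!}\right)_{1\leq i,j\leq3}.
\]
For $l=7$, the integral \eqref{eq:euler} is linear in $(w,\alpha)$ and symmetric in $\alpha_1,\alpha_2$. By Pieri's rule and the table, we obtain
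\[
a_0=61,\qquad b_0=323\sum_iw_i-C(\alpha_1+\alpha_2)
\]
for some constant $C$. For the scalar action, we have $w_i=1$, $\alpha_c=2$ and $b_0=7\cdot3\cdot61=1281$. This gives $C=245$.

For our action, $\sum w_i=18$ and $\alpha_1+\alpha_2=11$, and the twist lowers $b_0$ by $1281$. Hence
\[
b_0=323\cdot18-245\cdot11-1281=1838 .\qedhere
\]
\end{proof}
Let $p\in Y$ be the fixed point $\{x_3=y_3=y_4=y_5=0\}$. The weights on $T_p^*G$ are $j-i$, where $j$ runs over $3,3,4,5$ and $i$ over $0,1,2$. The six local equations of $Y$ have weights $2,3,4$ and $3,4,5$. So the weights on $T_p^*Y$ are
\begin{equation}\label{eq:cotangent}
1,\ 1,\ 2,\ 2,\ 3,\ 3 .
\end{equation}
Near $p$, we trivialize $L$ by its invariant section $x_0\wedge x_1\wedge x_2$. Let $\Lambda\subset H^0(Y,L)$ be the span of the Pl\"ucker coordinates of twisted weight at least $3$.
\begin{lemm}\label{lemm:smooth}
For a general $f\in\Lambda$, the component $f_0$ of weight $3$ has non-zero differential at $p$, and $X=\{f=0\}$ is smooth.
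\end{lemm}
\begin{proof}
The section $x_1\wedge x_2\wedge x_3$ has twisted weight $3$, and restricts to a non-zero linear form on $\Gr(3,E)\simeq\PP^3$ which vanishes at $p$. Thus $df_0(p)\neq0$ for general $f$. As $df_0(p)$ is a weight component of $df(p)$, the hypersurface $X$ is smooth at $p$.

Let $B\subset Y$ be the base scheme of $\Lambda$. By Bertini's theorem, $X$ is smooth outside $B$. The Pl\"ucker coordinates of twisted weight less than $3$ are
\[
\begin{array}{lll}
u_0=x_0\wedge x_1\wedge x_2,&u_1=x_0\wedge x_1\wedge x_3,&u_2=x_0\wedge x_2\wedge x_3,\\
u_3=x_0\wedge x_1\wedge y_3,&u_4=x_0\wedge x_2\wedge y_3,&u_5=x_0\wedge x_1\wedge y_4,
\end{array}
\]
and all the others vanish on $B$. The form $x_0\wedge\sigma_5=u_4+u_5$ vanishes on $Y$. The three-term Pl\"ucker relations with common factor $x_0$, for the quadruples $(x_1,x_2,x_3,y_3)$ and $(x_1,x_2,y_3,y_4)$, reduce on $B$ to $u_2u_3-u_1u_4=0$ and $u_4u_5=0$. Therefore $B$ is a closed subscheme of
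\[
\{u_4^2=u_2u_3-u_1u_4=0\}\subset\PP^4_{[u_0:\cdots:u_4]} .
\]
In particular $\dim B\leq2$. The quadric $u_2u_3=u_1u_4$ is singular only at $p$, so $\dim T_qB\leq3$ for $q\in B\setminus\{p\}$.

The differentials at $q$ of the elements of $\Lambda$ form the annihilator of $T_qB$ in $T_q^*Y$, which has dimension at least $3$. Hence being singular at $q$ imposes at least three linear conditions on $f\in\Lambda$. Since $\dim B\leq2$, a general $X$ is smooth along $B\setminus\{p\}$ as well.
\end{proof}
\begin{proof}[Proof of Theorem \ref{theo:two}]
Let $X$ be as in Lemma \ref{lemm:smooth}. By Lemma \ref{lemm:pic}, the Lefschetz theorem and the adjunction formula, $X$ is a Fano fivefold with $\Pic(X)=\Z L$ and $-K_X=2L$.

Choose local coordinates $z_1,\ldots,z_6$ of $Y$ at $p$ which are weight vectors with the weights \eqref{eq:cotangent}, and such that $z_6=f_0$. Then
\[
f=z_6+(\text{terms of weight at least }4).
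\]
So $z_1,\ldots,z_5$ are local coordinates on $X$. Let $v$ be the monomial valuation on $X$ with weights $(1,1,2,2,3)$ in these coordinates. It is divisorial with $A_X(v)=9$, and solving $f=0$ for $z_6$ shows that $v(z_6|_X)\geq4$. A section of $mL$ of weight $j$ is, near $p$, weighted homogeneous of degree $j$ in $z_1,\ldots,z_6$. Hence \eqref{eq:dominate} holds.

We apply Proposition \ref{prop:hyp} with $N=6$, $d=1$ and $\alpha=3$. By Lemma \ref{lemm:sigma2},
\[
S_L(v)\geq\frac16\left(\frac{1838}{61}-3\right)=\frac{1655}{366}.
\]
Consequently,
\[
\delta(X)\leq\frac{A_X(v)}{2S_L(v)}\leq\frac{9\cdot183}{1655}=\frac{1647}{1655}.\qedhere
\]
\end{proof}

\end{document}
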